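\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{rem}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Qc}{\mathcal{Q}}
\newcommand{\Tc}{\mathcal{T}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\rr}{\mathfrak{r}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\n}{\mathfrak{n}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\loc}{loc}
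\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}

\title{Heegner Points and Zero-Cycles on Kummer Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the local-global conjecture for zero-cycles of Colliot-Th\'el\`ene, Sansuc, Kato and Saito for the Kummer K3 surface of $E_1\times E_2$, for a positive proportion of pairs of elliptic curves $E_1,E_2$ over $\Q$. The result includes the $2$-primary part of the conjecture, and it assumes nothing about Tate--Shafarevich groups or about rational points. For almost all pairs we prove the conjecture up to a group killed by $2$.

Zero-cycles on the surface are generated by symbols attached to simultaneous quadratic twists of the two curves. We approximate local symbols by symbols of points over dihedral extensions of totally real fields. Heegner points supply enough of these points, and a Selmer group computation determines their local behavior.
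\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview and statement of the main results}

Let $X$ be a smooth projective geometrically connected variety over $\Q$. For a place $v$ write $X_v=X\times_\Q\Q_v$, and put
\[\CH_{0,\mathbf{A}}(X)=\prod_{v<\infty}\CH_0(X_v)\ \times\ \CH_0(X_\R)/N_{\C/\R}\CH_0(X_\C).\]
For an abelian group $B$ let $\widehat B=\varprojlim_n B/n$. The Brauer--Manin pairing gives a complex
\begin{equation}\label{E}\tag{E}
\widehat{\CH_0(X)}\longrightarrow\widehat{\CH_{0,\mathbf{A}}(X)}\longrightarrow\Hom(\Br X,\Q/\Z).
\end{equation}
This complex is conjectured to be exact for every $X$, and likewise over every number field. The conjecture goes back to Colliot-Th\'el\`ene and Sansuc \cite{CTS} and Kato and Saito \cite{KS}; see \cite{CT}, and \cite{Wittenberg} for the present formulation. It predicts that local zero-cycles can be approximated by a global one unless a Brauer class forbids it.

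We prove this conjecture for a large class of K3 surfaces. Throughout the paper $E_1$ and $E_2$ are elliptic curves over $\Q$ without complex multiplication, and $X$ is their \emph{Kummer surface}, the minimal resolution of $(E_1\times E_2)/\{\pm1\}$. We write $A_0\subseteq\CH_0$ for the classes of degree zero.

\begin{thm}\label{main}
Assume that:
\begin{enumerate}
\item\label{galois} For every prime $p$, the Galois modules $E_1[p]$ and $E_2[p]$ are absolutely irreducible and not isomorphic.
\item\label{odd} No odd prime divides the denominators of both $j(E_1)$ and $j(E_2)$.
\item\label{two} At the prime $2$, the curve $E_2$ has good reduction, while $E_1$ has multiplicative reduction and its discriminant is a square in $\Q_2$.
\end{enumerate}
Then the map $A_0(X)\to\prod_vA_0(X_v)/n$ is surjective for every $n\ge1$, and the complex \eqref{E} is exact for $X$.
\end{thm}

The proof treats one prime at a time, and gives the following.

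\begin{thm}\label{one prime}
Let $p$ be a prime such that $E_1[p]$ and $E_2[p]$ are absolutely irreducible and not isomorphic. For every $a\ge1$, the cokernel of $A_0(X)\to\prod_vA_0(X_v)/p^a$ is killed by $2$. It vanishes if $p$ is odd, and also if $p=2$ and conditions \eqref{odd} and \eqref{two} of Theorem \ref{main} hold.
\end{thm}

\begin{cor}\label{density}
Order the pairs of curves $E_i:y^2=x^3+a_ix+b_i$ with $a_i,b_i\in\Z$ by the height $\max_i(|a_i|^3,|b_i|^2)$. Then \eqref{E} is exact for a set of pairs of positive lower density. For a set of pairs of density one, the cokernel of $A_0(X)\to\prod_vA_0(X_v)/n$ is killed by $2$ for every $n$.
\end{cor}

\subsection{Some history of the conjecture}

Saito \cite{Saito} proved the conjecture for curves whose Jacobian has finite Tate--Shafarevich group, and Salberger \cite{Salberger} treated conic bundles over the projective line. Much of the later progress comes from the fibration method; see Liang \cite{Liang} and Harpaz and Wittenberg \cite{HW}. It concerns rationally connected varieties, and varieties fibered in them over a curve or a projective space.

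A K3 surface has no such fibration. Ieronymou \cite{Ieronymou} deduced approximation statements for zero-cycles on K3 surfaces from the assumption that the Brauer--Manin obstruction controls rational points over all number fields. Related conditional results are due to Balestrieri and Newton \cite{BN}.

The closest earlier work is that of Gazaki and Love \cite{GL}, who obtained the first unconditional evidence for K3 surfaces. For surfaces which are geometrically Kummer surfaces of split abelian surfaces, they prove the $p$-primary part of the conjecture in degree zero for infinitely many $p$, by showing that the local groups vanish. They also verify it at a particular prime, at which global cycles have to be constructed, for some Kummer surfaces of squares of CM curves. Those examples rest on computations with rational points by Gazaki and Koutsianas \cite{Gazaki}, extended by Wills \cite{Wills}. The recent papers \cite{CTSS,CTSk} address the existence of points, or of zero-cycles of degree one, on Kummer surfaces and related surfaces. Our surfaces have rational points, so for them the content of the conjecture is approximation. We are not aware of a K3 surface for which the whole conjecture has been established in the literature.

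\subsection{Overview of the method}

Points $P$ and $Q$ on the twists of $E_1$ and $E_2$ by the same $d$ define a class $\langle P,Q\rangle\in A_0(X)$, and norms of these \emph{symbols} generate $A_0(X)$. They are modeled on the symbols of Somekawa \cite{Somekawa} and Raskind and Spiess \cite{RS} for products of curves. The twists are what allow us to reach the $2$-primary part.

We realize a given local symbol at an inert place of a CM extension $K/F$, where $F$ is totally real. Let $L/K$ be a ring class extension with cyclic group $G$ of large $p$-power order, in which the bad places split completely. The local components of a point over $L$ can then be assembled into a vector with entries in the group ring of $G$ modulo $p$, which is a truncated polynomial ring. The local components of the norm of a symbol are read off from the product of two such vectors.

Two things are needed to control this product. The vectors must vanish to small order, which holds if both Mordell--Weil groups have rank close to $\#G$. We obtain this from Heegner points and the theorem of Cornut and Vatsal \cite{CV}. We must also be able to prescribe their leading coefficients. These are localizations of classes in a Selmer group over $K$, which we can move by changing the primes that ramify in $L$. Everything is twisted by a ring class character of odd order, and as a result the argument works at $p=2$ without change.

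The auxiliary primes and their local conditions come from the work of Kolyvagin \cite{Kolyvagin}, Mazur and Rubin \cite{MR} and Howard \cite{Howard}. Bertolini and Darmon \cite{BD} carried out Kolyvagin's descent with ring class twists. As in Taylor and Wiles \cite{TW}, we choose a bounded number of primes satisfying increasingly deep congruences. The idea of propagating nonvanishing to characters of $p$-power order ramified at such primes appears in the work of Kriz and Nordentoft \cite{KN} on Dirichlet twists.

\subsection{The role of the conditions in Theorem \ref{main}}

We do not prove the conjecture for every Kummer surface of product type. Condition \eqref{galois} is used in Lemma \ref{cheb}, to move the Selmer groups of the two curves independently. When $E_1[p]\cong E_2[p]$ the surface may carry transcendental Brauer classes, and our argument does not apply.

Conditions \eqref{odd} and \eqref{two} are used only in Proposition \ref{generation}, and only for $p=2$. Since the bad places are inert in $K$, our construction produces local symbols over fields of even residue degree. The two conditions guarantee that these generate the local Chow groups.

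\subsection{Definitions and notation}

For a finite extension $M'/M$, we write $N_{M'/M}$ both for the push-forward on Chow groups and for the trace on points of an elliptic curve. The quadratic twist of $E$ by $d$ is $E^d$, and the absolute Galois group of $M$ is $G_M$. We fix an embedding $\overline\Q\subseteq\C$ and write $\tau$ for complex conjugation. The norm of a prime $\q$ is $\Nm(\q)$.

We will often use the following consequence of Lang's theorem: if $E$ has good reduction over a nonarchimedean local field $M$ and $M'/M$ is unramified, then $N_{M'/M}:E(M')\to E(M)$ is surjective.

\section{Symbols on Kummer Surfaces}

In this section we describe generators for the local Chow groups, and reduce the results of the introduction to Theorem \ref{key} below.

\subsection{Twisted symbols}

Let $Y=(E_1\times E_2)/\{\pm1\}$, and let $M$ be a field of characteristic zero. The fiber of $X_M\to Y_M$ over a closed point $y$ is either a point or a projective line over the residue field of $y$. So $y$ has a lift with the same residue field, unique up to rational equivalence. Every integral curve in $Y_M$ lifts birationally, so lifting points is inverse to the push-forward $\CH_0(X_M)\to\CH_0(Y_M)$. We identify these two groups. Let $o\in Y(\Q)$ be the image of the origin.

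For $d\in M^\times$ there is a quotient map $\rho_d:E_1^d\times E_2^d\to Y_M$. Given $P\in E_1^d(M)$ and $Q\in E_2^d(M)$, define
\[\langle P,Q\rangle=[\rho_d(P,Q)]-[o]\in A_0(X_M).\]
This is compatible with extension of $M$.

\begin{lemma}\label{symbols}
The symbols have the following properties.
\begin{enumerate}
\item $\langle P,Q\rangle=0$ if $2P=0$ or $2Q=0$.
\item $\langle P,Q\rangle$ is additive in each variable.
\item If $M'/M$ is finite, $P\in E_1^d(M')$ and $Q\in E_2^d(M)$, then $N_{M'/M}\langle P,Q\rangle=\langle N_{M'/M}P,Q\rangle$. The same holds with the variables exchanged.
\item $A_0(X_M)$ is generated by the classes $N_{M'/M}\langle P,Q\rangle$, where $M'/M$ is finite, $d\in M'^\times$, $P\in E_1^d(M')$ and $Q\in E_2^d(M')$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $2P=0$, then the restriction of $\rho_d$ to $\{P\}\times E_2^d$ factors through $E_2^d/\{\pm1\}=\mathbb{P}^1$. Thus $[\rho_d(P,Q)]=[\rho_d(P,0)]$. The same argument on $E_1^d\times\{0\}$ gives $[\rho_d(P,0)]=[o]$. By symmetry this proves (1).

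Let $i_Q:E_1^d\to Y_M$ be the map $\rho_d(\,\cdot\,,Q)$. By (1) we have $\langle P,Q\rangle=i_{Q*}([P]-[0])$. The map $P\mapsto[P]-[0]$ to the Picard group is additive and commutes with norms, which gives (2) and (3).

Let $y\in Y_M$ be a closed point with residue field $M'$. The geometric fiber of $E_1\times E_2$ over $y$ has the form $\{\pm(P,Q)\}$, and $G_{M'}$ acts on it through a character of order at most two. So $y$ is the image of an $M'$-point of some twist, and $[y]-[M':M][o]=N_{M'/M}\langle P,Q\rangle$. This proves (4).
\end{proof}

\subsection{Generators for the local groups}

Let $M$ be a finite extension of $\Q_v$ with $v$ odd, and let $E/M$ have additive, potentially good reduction. The points of $E(M)$ reducing to the identity component form a pro-$v$ group. The component group has no element of order $4$, as the Kodaira type is not $\mathrm{I}_n^*$ with $n\ge1$. Hence
\begin{equation}\label{additive}
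E(M)=E(M)[2]+2E(M).
\end{equation}

\begin{lemma}\label{good places}
The group $A_0(X_\R)$ is divisible. If $v\nmid 2p$ is a prime of good reduction for $E_1$ and $E_2$, then $A_0(X_v)$ is $p$-divisible.
\end{lemma}
\begin{proof}
The group of points of an elliptic curve over $\R$ or $\C$ is the sum of its $2$-torsion and a divisible group. So the first claim follows from Lemma \ref{symbols}.

For the second, consider a symbol $\langle P,Q\rangle$ over a finite extension $M$ of $\Q_v$, with twisting parameter $d$. If $M(\sqrt d)/M$ is ramified, then $E_1^d$ has type $\mathrm{I}_0^*$. In this case $E_1^d(M)$ is the sum of its $2$-torsion and a pro-$v$ group, so the symbol is divisible by $p$. Otherwise both twists have good reduction. Then there is an unramified extension $M'/M$ over which $P=pP'$, and we can write $Q=N_{M'/M}Q'$. This gives $\langle P,Q\rangle=p\,N_{M'/M}\langle P',Q'\rangle$.
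\end{proof}

\begin{defn}\label{def B}
For a prime $v$, let $B_v\subseteq A_0(X_v)$ be the subgroup generated by the classes $N_{M'/\Q_v}\langle P,Q\rangle$, where $M/\Q_v$ is finite, $d\in M^\times$, $M'$ is the unramified quadratic extension of $M$, $P\in E_1^d(M')$ and $Q\in E_2^d(M')$.
\end{defn}

Restricting a symbol from $M$ to $M'$ and taking the norm multiplies it by $2$. Therefore
\begin{equation}\label{2A}
2A_0(X_v)\subseteq B_v.
\end{equation}

\begin{prop}\label{generation}
Under conditions \eqref{odd} and \eqref{two} of Theorem \ref{main}, we have $B_v=A_0(X_v)$ for every prime $v$.
\end{prop}
\begin{proof}
Take a finite extension $M/\Q_v$ and a symbol $\langle P,Q\rangle$ over $M$, with parameter $d$. We must show that its norm to $\Q_v$ lies in $B_v$. If one of $E_1^d$ and $E_2^d$ has good reduction, then the corresponding point is a norm from the unramified quadratic extension, and Lemma \ref{symbols}(3) applies. So assume that neither does.

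Let $v$ be odd. By condition \eqref{odd} one of the two twists, say $E_1^d$, has additive potentially good reduction. By \eqref{additive} and Lemma \ref{symbols} the symbol is divisible by $2$, and we conclude by \eqref{2A}.

Now let $v=2$. Twisting both curves by the unramified quadratic character of $\Q_2$ changes neither $X_v$ nor $B_v$. So we may assume that $E_1$ is a Tate curve. Its parameter $q$ is a square in $\Q_2$, because its discriminant $q\prod(1-q^n)^{24}$ is. Since $E_2^d$ has bad reduction, $M_d=M(\sqrt d)$ is a quadratic extension of $M$. Writing a bar for its nontrivial automorphism, we have
\[E_1^d(M)=\{u\in M_d^\times\mid u\bar u\in q^\Z\}/q^\Z,\]
and the norm $E_1^d(M_d)\to E_1^d(M)$ is $z\mapsto z/\bar z$. By Lemma \ref{symbols} we may multiply a representative $u$ of $P$ by any power of the $2$-torsion point $\sqrt q$, and thus arrange that $u\bar u=1$. Hilbert's Theorem 90 then gives $P=N_{M_d/M}P'$, and so $\langle P,Q\rangle=N_{M_d/M}\langle P',Q\rangle$. Over $M_d$ the curve $E_2^d$ has good reduction, which is the case already treated.
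\end{proof}

\begin{rem}
The local groups need not be divisible. Let $p$ be odd and $v\nmid2p$. Suppose that $E_1$ is a Tate curve over $\Q_v$ whose parameter is a $p$-th power, and that $E_2$ has good reduction with $p\mid\#E_2(\F_v)$. Let $P$ be the image of a uniformizer, and let $Q\notin pE_2(\Q_v)$. The Kummer class of $P$ is a ramified class in the direct summand $\mu_p$ of $E_1[p]$, and that of $Q$ is unramified and nonzero, so their cup product is nonzero. It detects the pull-back $2([P]-[0])\times([Q]-[0])$ of $\langle P,Q\rangle$ to $E_1\times E_2$. Thus $A_0(X_v)/p\ne0$.
\end{rem}

\subsection{A reduction}

From now on, fix a prime $p$ such that $E_1[p]$ and $E_2[p]$ are absolutely irreducible and not isomorphic. Let $S$ consist of $2$, $p$ and the primes of bad reduction of $E_1$ and $E_2$. Put $B=\bigoplus_{v\in S}B_v$, and let $Z\subseteq A_0(X)$ be the subgroup of classes whose image in $A_0(X_v)$ lies in $B_v$ for all $v\in S$. The remaining sections prove the following.

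\begin{thm}\label{key}
Every nonzero homomorphism $\alpha=(\alpha_v):B\to\F_p$ is nonzero on the image of $Z$.
\end{thm}

\begin{proof}[Proof that Theorem \ref{key} implies Theorem \ref{one prime}]
By Theorem \ref{key} the map $Z\to B/p$ is surjective, and hence so is $Z\to B/p^a$. By Lemma \ref{good places}, the places outside $S$ do not contribute to $\prod_vA_0(X_v)/p^a$. So the cokernel in Theorem \ref{one prime} is a quotient of $\bigoplus_{v\in S}A_0(X_v)/B_v$. Now apply \eqref{2A} and Proposition \ref{generation}.
\end{proof}

\begin{proof}[Proof that Theorem \ref{one prime} implies Theorem \ref{main}]
Let $\Pi=\prod_{v<\infty}A_0(X_v)$. The cokernel of $\lambda:A_0(X)\to\Pi$ is divisible by every prime, so $A_0(X)/n\to\Pi/n$ is surjective for every $n$. With Lemma \ref{good places} this gives the first claim.

The kernels of these maps have surjective transition maps. Indeed, if $\lambda(z)=ny$, write $y=\lambda(z')+my'$; then $\lambda(z-nz')\in nm\Pi$. It follows that $\widehat{A_0(X)}\to\widehat\Pi$ is surjective.

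The point $o$ splits off the degree at every place. The group $A_0(X_\R)/N_{\C/\R}A_0(X_\C)$ is divisible and killed by $2$, so it vanishes. Therefore
\[\widehat{\CH_{0,\mathbf{A}}(X)}=\Big(\Z/2\times\prod_{v<\infty}\widehat\Z\Big)\oplus\widehat\Pi.\]
By class field theory, the local degrees of an element orthogonal to $\Br\Q$ are the images of a single $\delta\in\widehat\Z$. Subtracting $\delta[o]$ leaves an element of $\widehat\Pi$, which we have shown to be global.
\end{proof}

\begin{proof}[Proof of Corollary \ref{density}]
By Duke \cite{Duke}, almost all elliptic curves have surjective mod $p$ representation for every $p$. By Jones \cite{Jones}, for almost all pairs the image of $G_\Q$ has index $4$ in $\{(g_1,g_2)\in\GL_2(\widehat\Z)^2\mid\det g_1=\det g_2\}$. This excludes complex multiplication. It also excludes $E_1[p]\cong E_2[p]$, which would force the index to be at least $\#\SL_2(\F_p)\ge6$. So condition \eqref{galois} holds with density one, and the second claim follows from Theorem \ref{one prime}.

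Condition \eqref{two} holds on a congruence class of coefficients modulo a power of $2$, on which we may assume that the two discriminants have constant $2$-adic valuation. They are coprime polynomials, and neither vanishes at all points modulo an odd prime. By \cite[Theorem 3.1]{Poonen}, the density of the set on which their odd parts are coprime is the product of the local densities, which is positive. Such pairs satisfy condition \eqref{odd}, and Theorem \ref{main} gives the first claim.
\end{proof}

\section{Auxiliary Fields and Heegner Points}\label{sec:heegner}

Fix $\alpha$ as in Theorem \ref{key}. It is nonzero on one of the generators in Definition \ref{def B}. Let $v_0\in S$, $M_0/\Q_{v_0}$ and $d_0\in M_0^\times$ be the prime, the field $M$ and the parameter of such a generator.

\subsection{The fields $F$ and $K$}\label{ssec:fields}

Choose a prime $r\notin S$ with $r>p+1$ and $r\equiv3\pmod4$, such that $p$ is a square modulo $r$. Then $p$ has odd order modulo every power of $r$. Also choose a finite set $T$ of primes, disjoint from $S\cup\{r\}$, whose Frobenius elements meet every conjugacy class of $\Gal(\Q(E_1[p],E_2[p])/\Q)$.

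By weak approximation and Krasner's lemma, there are a totally real field $F$ of large \emph{odd} degree and an element $d\in F^\times$ with the following properties. Here $U_v$ denotes the unramified extension of $\Q_v$ of the appropriate degree.
\begin{itemize}
\item $F\otimes\Q_{v_0}\cong M_0^4\times\Q_{v_0}\times U_{v_0}$. The element $d$ equals $d_0$ modulo squares in the first four factors, and is a square in the last two.
\item For the other $v\in S$, we have $F\otimes\Q_v\cong\Q_v\times U_v$, and $d$ is a square in both factors.
\item The primes of $T\cup\{r\}$ split completely in $F(\sqrt d)$.
\end{itemize}
Let $A_i=E_i^d$, an elliptic curve over $F$, and let $\n_i$ be its conductor. Let $\Sigma$ be the set of primes of $F$ which lie over $S$ or ramify in $F(\sqrt d)$. Fix a prime $\rr$ of $F$ over $r$.

Next choose a totally imaginary quadratic extension $K/F$ such that:
\begin{itemize}
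\item Every prime of $\Sigma$ is inert in $K$.
\item The prime $\rr$ and the primes over $T$ split in $K$.
\item $K/F$ ramifies at primes lying over two distinct odd rational primes.
\end{itemize}
The image of $G_{K(\sqrt d)}$ in $\Gal(\Q(E_1[p],E_2[p])/\Q)$ meets every conjugacy class, so it is the whole group. Thus $A_1[p]$ and $A_2[p]$ are absolutely irreducible and not isomorphic as $G_K$-modules.

Conductor exponents do not change in unramified extensions, so the exponents of $\n_i$ at the primes over $S$ occur in equal pairs. At all other primes the exponent is $0$ or $2$. If $\eta$ is the quadratic character of $K/F$, it follows that
\begin{equation}\label{sign}
(-1)^{[F:\Q]}\eta(\n_i)=-1\qquad(i=1,2).
\end{equation}

For a nonzero ideal $\cc\subseteq\Oc_F$, let $\Oc_\cc=\Oc_F+\cc\Oc_K$. Let $K[\cc]$ be the abelian extension of $K$ with group $\widehat K^\times/K^\times\widehat F^\times\widehat\Oc_\cc^\times$, where hats now denote finite adeles. It is Galois over $F$, and $\tau$ acts on $\Gal(K[\cc]/K)$ by inversion. A prime of $F$ which is inert in $K$ and prime to $\cc$ splits completely in $K[\cc]/K$. We use the same letter for an inert prime and the prime of $K$ above it, and for a finite set of primes and their product.

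For an inert prime $\q$ put $C_\q=(\Oc_K/\q)^\times/(\Oc_F/\q)^\times$, a cyclic group of order $\Nm(\q)+1$.

\begin{lemma}\label{ring class}
If $\Qc$ is a finite set of inert primes not dividing $\cc$, then the natural map $\prod_{\q\in\Qc}C_\q\to\Gal(K[\cc\Qc]/K[\cc])$ is an isomorphism.
\end{lemma}
\begin{proof}
The map is surjective, and its kernel comes from elements $y\in K^\times\cap\widehat F^\times\widehat\Oc_K^\times$. It suffices to show that these lie in $F^\times$. The unit $y/\bar y$ is a root of unity. Since $K/F$ ramifies above two distinct rational primes, the only roots of unity in $K$ are $\pm1$. If $\bar y=-y$, then $y$ has odd valuation at an odd ramified prime, which is impossible for an element of $\widehat F^\times\widehat\Oc_K^\times$. So $\bar y=y$.
\end{proof}

\subsection{Heegner points}

We will use the following results.

\smallskip
\noindent\emph{Modularity.} Elliptic curves over $\Q$ are modular \cite{BCDT}, and every classical newform of weight at least two has a base change to every totally real field \cite[Theorem 1.2]{Dieulefait}. After twisting, it follows that $A_i$ corresponds to a cuspidal representation $\pi_i$ over $F$ of parallel weight two, trivial central character and level $\n_i$. As $A_i$ has no complex multiplication, $\pi_i\not\cong\pi_i\otimes\eta$.

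\smallskip
\noindent\emph{Nonvanishing} \cite[Theorem 1.5]{CV}. Let $\pi$ be such a representation, of level $\n$. Suppose that $\n$, $\rr$ and the discriminant of $K/F$ are pairwise coprime, and that the root number $(-1)^{[F:\Q]}\eta(\n)$ is $-1$. Then for all large $e$ there is a character $\chi$ of $\Gal(K[\rr^\infty]/K)$, of conductor $\rr^e$ and trivial on the torsion subgroup, with $L'(1/2,\pi\times\chi)\ne0$.

\smallskip
\noindent\emph{The Gross--Zagier formula} \cite[Theorems 1.2 and 1.3]{YZZ}. Suppose that the root number is $-1$ and $L'(1/2,\pi_i\times\chi)\ne0$. Then there are a Shimura curve over $F$, a parametrization $f$ of $A_i$ by this curve (normalized using the Hodge class), and a point $\xi$ with CM by $K$, such that $f(\xi)$ has nonzero $\chi$-component in $A_i(K^{\mathrm{ab}})\otimes\C$.

\smallskip
Write $a_\q(A_i)$ for the trace of Frobenius at a prime $\q$ of good reduction.

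\begin{prop}\label{heegner}
There are a cyclic extension $H/K$ of $r$-power degree, contained in $K[\rr^\infty]$ and ramified above $\rr$, a finite set $\Sigma'\supseteq\Sigma\cup\{\rr\}$ of primes of $F$, and points $y_i\in A_i(H)$ for $i=1,2$, with the following properties.
\begin{enumerate}
\item The point $y_i$ has nonzero component at every faithful character of $\Gal(H/K)$.
\item Let $\Qc$ be a nonempty finite set of inert primes outside $\Sigma'$, and let $L/K$ be a subextension of $K[\Qc]$ which is totally ramified at the primes of $\Qc$. Then there is a point $z_i\in A_i(LH)$ such that, modulo torsion,
\[N_{LH/H}\,z_i=\Big(\prod_{\q\in\Qc}a_\q(A_i)\Big)y_i.\]
\end{enumerate}
\end{prop}
\begin{proof}
Since $F_\rr=\Q_r$, the quotient of $\Gal(K[\rr^\infty]/K)$ by its torsion is $\Z_r$. For large $e$, its characters of conductor $\rr^e$ all have the same order. They therefore cut out one field $H$, and they are conjugate under $\Gal(\overline\Q/\Q)$.

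By \eqref{sign}, we may take $e$ so large that the results above apply to both curves. For each $i$ we get a point $f(\xi)$ with nonzero component at one of these characters, and hence at all of them. As the central character is trivial, we may replace $f$ by a multiple which factors through the quotient of the Shimura curve by $\widehat F^\times$. On this quotient $\xi$ is defined over some $K[\cc]$, which we take to contain $H$. Then $y_i=N_{K[\cc]/H}f(\xi)$ satisfies (1).

Let $\Sigma'$ contain $\Sigma$, $\rr$ and, for both curves, the primes dividing $\cc$, the level of the Shimura curve or its discriminant. Take $\Qc$ as in (2). By the distribution relation for CM points \cite[Section 4]{Nekovar} and Lemma \ref{ring class}, the Hecke translate $(\prod_{\q\in\Qc}T_\q)\xi$ is the trace from $K[\cc\Qc]$ to $K[\cc]$ of a single CM point $\xi_\Qc$. Since $T_\q$ acts on $f$ by $a_\q(A_i)$ modulo torsion, the point $z_i=N_{K[\cc\Qc]/LH}f(\xi_\Qc)$ satisfies (2).
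\end{proof}

\subsection{Growth of the rank}

Let $\Delta=\Gal(H/K)$, and fix a faithful character $\chi:\Delta\to\overline\Q_p^\times$. The ring $\Oc=\Z_p[\chi]$ is unramified over $\Z_p$; let $k=\Oc/p$. Put $\chi_1=\chi$ and $\chi_2=\chi^{-1}$. For a finite abelian $p$-extension $L/K$, identify $\Gal(LH/K)$ with $\Gal(L/K)\times\Delta$ and define
\[\Lambda_i(L)=\{P\in A_i(LH)\otimes\Oc\mid\delta P=\chi_i(\delta)^{-1}P\text{ for all }\delta\in\Delta\}.\]
This is a direct summand of $A_i(LH)\otimes\Oc$. Since $A_i[p]$ is absolutely irreducible, it has no nonzero point over an abelian extension of $K$. So $\Lambda_i(L)$ is a free $\Oc$-module.

The projection of $y_i$ to $\Lambda_i(K)$ is nonzero. Let $p^{t_i}$ be the largest power of $p$ dividing it in $\Lambda_i(K)$.

\begin{lemma}\label{levels}
In Proposition \ref{heegner}(2), suppose that $L/K$ is cyclic of degree $p^N$ and that every $a_\q(A_i)$ is nonzero. Then the characters of $\Gal(L/K)$ of order $p^j$ all occur in $\Lambda_i(L)\otimes_\Oc\overline\Q_p$, for all but at most
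\[t_i+\sum_{\q\in\Qc}\ord_pa_\q(A_i)\]
values of $j\in\{1,\ldots,N\}$.
\end{lemma}
\begin{proof}
Let $\gamma$ generate $\Gal(L/K)$, and let $z$ be the projection of $z_i$ to $\Lambda_i(L)$. The cyclotomic polynomials $\Phi_{p^j}$ are irreducible over the fraction field of $\Oc$. So the characters of a given order either all occur or all fail to occur. Let $J$ be the set of $j\in\{1,\ldots,N\}$ for which they occur. Then $z'=\prod_{j\in J}\Phi_{p^j}(\gamma)z$ is killed by $\gamma-1$, and so lies in $\Lambda_i(K)$. As $\Phi_{p^j}(1)=p$, we get
\[N_{LH/H}\,z=\prod_{j=1}^N\Phi_{p^j}(\gamma)z=p^{N-\#J}z'.\]
Comparing this with Proposition \ref{heegner}(2) gives the bound on $N-\#J$.
\end{proof}

\section{Auxiliary Primes and Selmer Groups}

Let $V_i=A_i[p]\otimes k(\chi_i)$, a two-dimensional representation of $G_K$ over $k$. Its conjugate by $\tau$ is isomorphic to $V_i^\tau=A_i[p]\otimes k(\chi_i^{-1})$, which the Weil pairing identifies with the Cartier dual of $V_i$.

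\subsection{Admissible primes}

For $N\ge1$, let $K_N$ be obtained from $K$ by adjoining all $p^N$-th roots of all $b\in K^\times$ such that $b\bar b=1$ and the divisor of $b$ is divisible by $p^N$. There are finitely many such $b$ modulo $p^N$-th powers. So $K_N$ is a finite Galois extension of $F$. It contains $\mu_{p^N}$, and it is metabelian over $K$. Put $H'=H(A_1[p],A_2[p])$.

\begin{lemma}\label{g0}
There is an element $g_0\in G_{H'}$, acting trivially on every $K_N$, such that $\tau g_0$ has nonzero trace on both $T_pA_1$ and $T_pA_2$.
\end{lemma}
\begin{proof}
Let $\Gamma$ be the closed second derived subgroup of $G_{H'}$. It acts trivially on each $K_N$. By Serre's open image theorem \cite{Serre}, its image on $T_pA_i$ is an open subgroup of $\SL_2(\Z_p)$. The function $g\mapsto\tr(\tau g)$ is a nonzero regular function on $\SL_2$. So for each $i$ it vanishes only on a subset of $\Gamma$ of Haar measure zero.
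\end{proof}

Fix such a $g_0$, and let $b_0$ be the larger of the $p$-adic valuations of the two traces. It is important that $b_0$ does not depend on $N$.

\begin{defn}
A prime $\q\notin\Sigma'$ of $F$ is \emph{$N$-admissible} if it is unramified in $K_NH'$, its Frobenius in $\Gal(K_NH'/F)$ is conjugate to $\tau$, and $\ord_pa_\q(A_i)\le b_0$ for $i=1,2$.
\end{defn}

Such a prime is inert in $K$ and satisfies $\Nm(\q)\equiv-1\pmod{p^N}$, and $G_{K_\q}$ acts trivially on $V_1$ and $V_2$.

\begin{lemma}\label{cyclic}
If $\Qc$ is a nonempty finite set of $N$-admissible primes, then $K[\Qc]$ contains a cyclic extension of $K$ of degree $p^N$ which is totally ramified at every prime of $\Qc$.
\end{lemma}
\begin{proof}
It is enough to find, for each $\q\in\Qc$, a homomorphism $\Gal(K[\q]/K)\to\Z/p^N$ which is surjective on the inertia group $C_\q$, since we can then add these homomorphisms. We have $C_\q/p^N\cong\Z/p^N$, which is an injective $\Z/p^N$-module. So it suffices to show that $C_\q/p^N$ injects into $\Gal(K[\q]/K)/p^N$.

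The map $u\mapsto u/\bar u$ identifies $C_\q$ with the group of elements of norm one in $\Oc_K/\q$. Suppose that a unit $u$ of $K_\q$ becomes a $p^N$-th power in $\Gal(K[\q]/K)$. As an idele, $u$ then lies in $z^{p^N}y\,\widehat F^\times(\Oc_F+\q\Oc_K)^{\wedge\,\times}$ for some $z\in\widehat K^\times$ and $y\in K^\times$. Put $b=y/\bar y$. Then $b\bar b=1$, the divisor of $b$ is divisible by $p^N$, and
\[u/\bar u\equiv(z_\q/\bar z_\q)^{p^N}b\pmod\q.\]
A $p^N$-th root $\zeta\in K_N$ of $b$ has complex absolute value one, so $\tau\zeta=\zeta^{-1}$. Choose a prime of $K_N$ over $\q$ whose Frobenius is $\tau$. Modulo this prime we have $\zeta^{\Nm(\q)+1}\equiv1$, so $\zeta$ reduces to an element of norm one in $\Oc_K/\q$. Hence $u$ is a $p^N$-th power in $C_\q$.
\end{proof}

For an admissible prime $\q$, the unramified subspace $H^1_f(K_\q,V_i)$ is identified with $V_i$ by evaluation at a Frobenius element.

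\begin{lemma}\label{cheb}
For $i=1,2$, let $\Tc_i\subseteq H^1(K,V_i)$ be a finite-dimensional subspace and let $\varphi_i:\Tc_i\to V_i$ be a $k$-linear map. For every $N$ there are infinitely many $N$-admissible primes $\q$ at which $\Tc_1$ and $\Tc_2$ are unramified and such that, for a suitable choice of Frobenius element, $\loc_\q$ is equal to $\varphi_i$ on $\Tc_i$ for both $i$.
\end{lemma}
\begin{proof}
Let $\Omega_0=K_N(A_1[p^{b_0+1}],A_2[p^{b_0+1}])$ and $\Omega=\Omega_0H$. The prime factors of $[\Omega_0:K]$ are at most $p+1<r$, so $\Gal(\Omega/K)=\Gal(\Omega_0/K)\times\Delta$. The group $\Delta$ has order prime to $p$ and no nonzero fixed vector in $V_i$. Thus $H^1(\Omega/K,V_i)=0$, and $\Tc_i$ injects into $\Hom(G_\Omega,V_i)$.

Consider $V_1,V_1^\tau,V_2,V_2^\tau$ as $\F_p[G_K]$-modules. Each is the tensor product of an absolutely irreducible representation of $\Gal(\Omega_0/K)$ and the simple $\F_p[\Delta]$-module $k(\chi^{\pm1})$. So each is simple, with endomorphism ring $k$. Since $p$ has odd order modulo $\#\Delta$, the $\F_p[\Delta]$-modules $k(\chi)$ and $k(\chi^{-1})$ are not isomorphic. Also $A_1[p]\not\cong A_2[p]$. Hence the four modules are pairwise nonisomorphic.

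We claim that the map
\[G_\Omega\to\bigoplus_{i=1}^2\Hom_k(\Tc_i,V_i)^{\oplus2},\qquad g\mapsto\big(t\mapsto t(g),\ t\mapsto t(\tau g\tau)\big)\]
is surjective. It is $G_K$-equivariant, if the action on the second copy of each summand is conjugated by $\tau$. The four summands are then distinct isotypic components of a semisimple module, so it suffices to check surjectivity on each of them. A proper submodule of $\Hom_k(\Tc_i,V_i)$ is killed by a nonzero equivariant map to $V_i$. As the endomorphism ring is $k$, every such map is evaluation at some nonzero $t\in\Tc_i$. Since $t$ is nonzero on $G_\Omega$, the claim follows.

Put $\theta=\tau g_0$. The classes in $\Tc_i$ restrict to homomorphisms on $G_{H'}$, and this group contains $g_0$, $\theta^2$ and $G_\Omega$. For $g\in G_\Omega$ we therefore have
\[t\big((\theta g)^2\big)=t(\theta^2)+t(\theta^{-1}g\theta)+t(g)=t(\theta^2)+t(\tau g\tau)+t(g).\]
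By the claim we can choose $g$ so that this equals $\varphi_i(t)$ for all $t\in\Tc_i$ and both $i$. By the Chebotarev density theorem, infinitely many primes $\q$ have Frobenius $\theta g$ in a finite Galois extension of $F$ which contains $\Omega$ and splits all these classes. They satisfy $a_\q(A_i)\equiv\tr(\theta\mid T_pA_i)\pmod{p^{b_0+1}}$, so all but finitely many of them have the required properties.
\end{proof}

\subsection{Selmer groups}

The primes $w\in\Sigma$ split completely in $H/K$. Fix an embedding $\iota_w:\overline\Q\to\overline{K_w}$ for each of them. Then the restriction of $V_i$ to $G_{K_w}$ is $A_i[p]\otimes k$, and the Kummer map gives a subspace
\[\Kc_i=\bigoplus_{w\in\Sigma}A_i(K_w)\otimes k\subseteq\bigoplus_{w\in\Sigma}H^1(K_w,V_i).\]
At the primes above $\rr$, inertia acts on $V_i$ and on its dual by a nontrivial scalar character, and $r\ne p$. So the local cohomology vanishes there, and we may ignore these primes.

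Let $\q$ be admissible. The field $K_\q$ contains $\mu_p$ and $\mu_4$. Hence $H^1(K_\q,\F_p)$ is two-dimensional, and its cup product is perfect and alternating. The characters which correspond, under local reciprocity, to characters of $K_\q^\times/F_\q^\times$ form a line $\ell_\q$ complementary to the unramified line. Define the \emph{transverse} subspace $H^1_{tr}(K_\q,V_i)=\ell_\q\otimes V_i$, so that
\[H^1(K_\q,V_i)=H^1_f(K_\q,V_i)\oplus H^1_{tr}(K_\q,V_i).\]

\begin{defn}
Let $\Qc$ be a finite set of admissible primes. Let $\Sel_i^\Sigma(\Qc)\subseteq H^1(K,V_i)$ be the space of classes which are transverse at $\Qc$ and unramified outside $\Sigma\cup\Qc$. Let $\Sel_i(\Qc)$ be the subspace of classes $c$ with $\loc_\Sigma c\in\Kc_i$.
\end{defn}

These spaces are finite-dimensional. Conjugation by $\tau$ gives a $k$-linear isomorphism $t\mapsto t^\tau$ from $H^1(K,V_i)$ to $H^1(K,V_i^\tau)$. It gives compatible local isomorphisms at the inert primes, which preserve the Kummer, unramified and transverse subspaces. For inert $w$ we thus have a perfect pairing $(c,t)_w=\inv_w(c\cup t^\tau)$ on $H^1(K_w,V_i)$. The Kummer subspaces at $\Sigma$, and the unramified and transverse subspaces at admissible primes, are their own orthogonal complements. Write $(\ ,\ )_\Sigma=\sum_{w\in\Sigma}(\ ,\ )_w$.

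We need two consequences of global duality; see \cite[Theorem 2.3.4]{MR}. First, if $\q\notin\Qc$ is admissible, $c\in\Sel_i(\Qc\cup\{\q\})$ and $t\in\Sel_i^\Sigma(\Qc)$, then
\begin{equation}\label{reciprocity}
(c,t)_\Sigma+(c,t)_\q=0.
\end{equation}
Second,
\begin{equation}\label{PT}
\{a\in\Kc_i\mid(a,t)_\Sigma=0\text{ for all }t\in\Sel_i^\Sigma(\Qc)\}=\loc_\Sigma\Sel_i(\Qc).
\end{equation}

\begin{lemma}\label{switch}
Let $\Qc$ be a finite set of $N$-admissible primes, with $\Sel_1(\Qc)$ and $\Sel_2(\Qc)$ nonzero. Take any $a_1\in\Kc_1$ and $a_2\in\Kc_2$. There is an $N$-admissible prime $\q\notin\Qc$ such that $\Qc'=\Qc\cup\{\q\}$ satisfies the following for $i=1,2$.
\begin{enumerate}
\item If $\dim\Sel_i(\Qc)\ge2$, then $\dim\Sel_i(\Qc')=\dim\Sel_i(\Qc)-2$.
\item If $\Sel_i(\Qc)$ is spanned by one class $c_i$, then $\Sel_i(\Qc')$ is either zero or spanned by a class $c_i'$ with $\loc_\Sigma c_i'\in a_i+k\loc_\Sigma c_i$.
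\end{enumerate}
\end{lemma}
\begin{proof}
We apply Lemma \ref{cheb} with $\Tc_i=\Sel_i^\Sigma(\Qc)$. The two maps $\varphi_i$ can be chosen separately, so we drop the index $i$.

In case (1), choose $\varphi$ with $\varphi(\Sel(\Qc))=V$. For $c'\in\Sel(\Qc')$, applying \eqref{reciprocity} to all $t\in\Sel(\Qc)$ shows that $\loc_\q c'$ is orthogonal to $H^1_f(K_\q,V)$. Being transverse, it is zero. So $\Sel(\Qc')$ is the kernel of $\varphi$ on $\Sel(\Qc)$.

In case (2), choose a basis $e,e'$ of $V$ and a linear form $\mu$ on $\Tc$ with $\mu(c)=1$. Define
\[\varphi(t)=\mu(t)e+(a,t)_\Sigma\,e'.\]
Since $(a,c)_\Sigma=0$, we have $\varphi(c)=e$. A class in $\Sel(\Qc')$ which vanishes at $\q$ lies in $kc$, and is therefore zero. So a class $c'\in\Sel(\Qc')$ is determined by the linear form $(c',\,\cdot\,)_\q$ on $H^1_f(K_\q,V)=V$. By \eqref{reciprocity} with $t=c$, this form kills $e$. Hence $\dim\Sel(\Qc')\le1$.

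If $c'\ne0$, scale it so that $(c',e')_\q=-1$. Then \eqref{reciprocity} says that $(c',t)_\Sigma=(a,t)_\Sigma$ for all $t\in\Tc$. By \eqref{PT}, we get $\loc_\Sigma c'-a\in k\loc_\Sigma c$.
\end{proof}

\section{The Construction of Global Cycles}

We can now prove Theorem \ref{key}. For $w\in\Sigma$ lying over $v\in S$, the extension $K_w/F_w$ is unramified quadratic and $d\in F_w^\times$. So the norms of symbols on $A_1(K_w)\times A_2(K_w)$ lie in $B_v$. The formula
\[\beta\big((P_w),(Q_w)\big)=\sum_{v\in S}\sum_{w\mid v}\alpha_v\big(N_{K_w/\Q_v}\langle P_w,Q_w\rangle\big)\]
therefore extends to a $k$-bilinear form $\beta:\Kc_1\times\Kc_2\to k$. It is block diagonal, and the four primes with completion $M_0$ give nonzero blocks. Hence
\begin{equation}\label{rank}
\rank\beta\ge4.
\end{equation}

\subsection{From Selmer classes to cycles}

Let $D=\max_i\dim\Sel_i(\varnothing)$. We will use at most $s=D+1$ auxiliary primes. Put
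\[C=D+2s,\qquad b=t_1+t_2+2sb_0.\]
Fix $m\ge3$ with $p^m>4C$, and let $N=(b+1)m$.

\begin{prop}\label{cycles}
Let $\Qc$ be a nonempty set of at most $s$ primes which are $N$-admissible. Then:
\begin{enumerate}
\item $\Sel_1(\Qc)$ and $\Sel_2(\Qc)$ are nonzero.
\item If they are spanned by single classes $c_1$ and $c_2$ with $\beta(\loc_\Sigma c_1,\loc_\Sigma c_2)\ne0$, then $\alpha$ is nonzero on the image of $Z$.
\end{enumerate}
\end{prop}
\begin{proof}
Take a cyclic extension of degree $p^N$ as in Lemma \ref{cyclic}. In Lemma \ref{levels}, at most $b$ values of $j$ are exceptional for one curve or the other. Divide $\{1,\ldots,N\}$ into $b+1$ blocks of $m$ consecutive integers. One block contains no exceptional value; let $n\ge m$ be its largest element. Let $L/K$ be the subextension of degree $p^n$. Then
\begin{equation}\label{lower}
\rank_\Oc\Lambda_i(L)\ge p^n-p^{n-m}\qquad(i=1,2).
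\end{equation}
Let $\gamma$ generate $G=\Gal(L/K)$. Put $x=\gamma-1$ and $R=k[G]=k[x]/(x^{p^n})$. The Kummer map embeds $W_i=\Lambda_i(L)/p$ as an $R$-submodule of $H^1(L,V_i)$. Since $V_i^{G_L}=0$, restriction identifies $H^1(K,V_i)$ with $H^1(L,V_i)[x]$.

\smallskip
\noindent\emph{Step 1: the structure of $W_i$.} The extension $L/K$ is unramified outside $\Qc$, and the primes of $\Sigma$ split completely in it. So a class in $W_i[x]\subseteq H^1(K,V_i)$ is unramified outside $\Sigma\cup\Qc$, and its localization at $\Sigma$ lies in $\Kc_i$. It follows that
\begin{equation}\label{socle}
\dim W_i[x]\le\dim\Sel_i(\varnothing)+2\#\Qc\le C.
\end{equation}

We claim that $W_i[x]\cap xW_i\subseteq\Sel_i(\Qc)$. Suppose that $c=xu$ with $x^2u=0$. By Shapiro's lemma, $H^1(L,V_i)=H^1(K,V_i\otimes R)$. No subquotient of $V_i\otimes R$ has nonzero $G_K$-invariants, so $u$ comes from $H^1(K,V_i\otimes R[x^2])$. The $G_K$-module $R[x^2]$ is an extension of $k$ by $k$, whose class is a nonzero character $\psi:G\to\F_p$. As $c$ lifts along this extension, $\psi\cup c=0$. At $\q\in\Qc$ the character $\psi$ is ramified and trivial on $F_\q^\times$, so it spans $\ell_\q$. This line is its own orthogonal complement. Hence $c$ is transverse at $\q$, proving the claim.

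For $j\ge2$, multiplication by $x^{j-1}$ therefore embeds $W_i[x^j]/W_i[x^{j-1}]$ in $\Sel_i(\Qc)$. If $\Sel_i(\Qc)$ were zero, we would get $\dim W_i\le C$, contradicting \eqref{lower}. This proves (1).

Now assume the hypotheses of (2). Let $j_i$ be the least integer with $x^{j_i}W_i=0$. By \eqref{socle} we have $\dim W_i\le C+j_i-1$. So by \eqref{lower}, $j_i\ge2$ and $e_i=p^n-j_i$ is at most $p^{n-m}+C$. Our choice of $m$ gives
\begin{equation}\label{small}
e_1+e_2\le2p^{n-m}+2C<p^n.
\end{equation}
The nonzero space $x^{j_i-1}W_i$ is contained in $\Sel_i(\Qc)=kc_i$. So we can choose $u_i\in W_i$ with $x^{j_i-1}u_i=c_i$.

\smallskip
\noindent\emph{Step 2: local components of global symbols.} The primes of $\Sigma$ split completely in $LH/K$, so the embeddings $\iota_w$ give a map $\iota:A_i(LH)\otimes\Oc\to\Kc_i$. For $P\in A_1(LH)$ and $Q\in A_2(LH)$, consider $z=N_{LH/\Q}\langle P,Q\rangle\in A_0(X)$. Its image at $v\in S$ is
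\[\sum_{w\mid v}\ \sum_{\sigma\in G\times\Delta}N_{K_w/\Q_v}\langle\iota_w\sigma P,\iota_w\sigma Q\rangle.\]
Hence $z\in Z$, and $\alpha(z)=\sum_{\sigma\in G\times\Delta}\beta(\iota\sigma P,\iota\sigma Q)$.

Suppose that $\alpha$ vanishes on the image of $Z$. By linearity, the last sum then vanishes for all $P\in\Lambda_1(L)$ and $Q\in\Lambda_2(L)$. The group $\Delta$ acts on these two modules by inverse characters, and its order is prime to $p$. Therefore
\begin{equation}\label{vanish}
\sum_{\sigma\in G}\beta(\iota\sigma u,\iota\sigma u')=0\qquad\text{for all }u\in W_1,\ u'\in W_2.
\end{equation}

\smallskip
\noindent\emph{Step 3: leading terms.} The map $\Theta_i:W_i\to\Kc_i\otimes_kR$ given by $u\mapsto\sum_{\sigma\in G}\iota(\sigma u)\otimes\sigma^{-1}$ is $R$-linear. Since $\sum_{\sigma\in G}\sigma=x^{p^n-1}$ in $R$, we have
\[x^{j_i-1}\Theta_i(u_i)=\Theta_i(c_i)=\loc_\Sigma c_i\otimes x^{p^n-1}.\]
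It follows that
\[\Theta_i(u_i)\equiv\loc_\Sigma c_i\otimes x^{e_i}\pmod{x^{e_i+1}}.\]
Let $*$ be the involution of $R$ which inverts the elements of $G$; it satisfies $x^*\equiv-x\pmod{x^2}$. Extending $\beta$ to an $R$-bilinear form, we get
\[\beta\big(\Theta_1(u_1),\Theta_2(u_2)^*\big)\equiv(-1)^{e_2}\beta(\loc_\Sigma c_1,\loc_\Sigma c_2)\,x^{e_1+e_2}\pmod{x^{e_1+e_2+1}}.\]
By \eqref{small} this is a nonzero element of $R$. On the other hand, its coefficient at $\rho\in G$ is $\sum_{\sigma\in G}\beta(\iota\sigma u_1,\iota\sigma\rho u_2)$, which vanishes by \eqref{vanish}. This contradiction proves (2).
\end{proof}

\subsection{The choice of $\Qc$}

\begin{proof}[Proof of Theorem \ref{key}]
The group $\Sel_i(\varnothing)$ contains $\Lambda_i(K)/p$, which is nonzero by Proposition \ref{heegner}(1). Starting from the empty set, apply Lemma \ref{switch} $D$ times in succession, with $a_1=a_2=0$. By Proposition \ref{cycles}(1), both Selmer groups are nonzero at every stage. Each step lowers a dimension that is at least two, and preserves a dimension equal to one. We arrive at a set $\Qc$ of $D\ge1$ primes for which $\Sel_i(\Qc)=kc_i$ is one-dimensional for both $i$.

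Put $h_i=\loc_\Sigma c_i$. If $\beta(h_1,h_2)\ne0$, then we are done by Proposition \ref{cycles}(2). Suppose that $\beta(h_1,h_2)=0$. The subspaces
\[\{a\in\Kc_1\mid\beta(a,h_2)=0\}\qquad\text{and}\qquad\{a\in\Kc_2\mid\beta(h_1,a)=0\}\]
have codimension at most one. By \eqref{rank} they contain vectors $a_1$ and $a_2$ with $\beta(a_1,a_2)\ne0$.

Apply Lemma \ref{switch} once more, with these vectors. We obtain a set $\Qc'$ of $s$ primes. By Proposition \ref{cycles}(1), $\Sel_i(\Qc')$ is spanned by a class $c_i'$ with $\loc_\Sigma c_i'=a_i+\mu_ih_i$ for some $\mu_i\in k$. Whatever the scalars $\mu_i$ are, we have
\[\beta(a_1+\mu_1h_1,\ a_2+\mu_2h_2)=\beta(a_1,a_2)\ne0.\]
So Proposition \ref{cycles}(2) applies to $\Qc'$.
\end{proof}

This proves Theorem \ref{key}, and with it Theorems \ref{main} and \ref{one prime} and Corollary \ref{density}.

\end{document}
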